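# An Orlicz sequence space that is not primary

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $1<p<\infty$ we construct a reflexive Orlicz sequence space, with both indices equal to $p$, that is the direct sum of two subspaces neither of which has an unconditional finite-dimensional decomposition. Thus a Banach space with a symmetric basis need not be primary, and its complemented subspaces need not have unconditional bases. The results hold over both the real and the complex field.

## 1. Introduction

A Banach space $X$ is *primary* if $X\cong Y\oplus Z$ implies $Y\cong X$ or $Z\cong X$. We consider two classical problems.

**Problem 1.** Is every Banach space with a symmetric basis primary?

**Problem 2.** Does every complemented subspace of a space with an unconditional basis have an unconditional basis?

### Previous results

Let $X$ have a symmetric basis. Casazza and Lin [CL] proved that in every decomposition of $X$ one summand contains a complemented copy of $X$. Casazza, Kottman and Lin [CKL] obtained primariness results for sums such as $\ell_p(X)$, where Pełczyński's decomposition method applies. Acuaviva and Kania [AK] recently gave a uniform operator version: the identity of $X$ factors through $T$ or $1-T$ for every operator $T$, with a uniform bound. They note that the step from such a dichotomy to primariness is unavailable for certain spaces with symmetric bases.

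The catalogue of primary spaces in [AK] nevertheless includes an entry "reflexive spaces with symmetric basis", attributed to a 1992 paper of Y.-H. Lin that I have not seen. Read as an unrestricted assertion of primariness, that entry is contradicted by Theorem 1 below. The factorisation property recorded in the same entry is unaffected.

The 2025 survey [HT] lists Problem 2 as open. The main positive result, due to Kalton and Wood, concerns 1-complemented subspaces of complex spaces with a 1-unconditional basis. For the analogous problem on Banach lattices, de Hevia, Martínez-Cervantes, Salguero-Alarcón and Tradacete found a nonseparable counterexample, using a space of Plebanek and Salguero-Alarcón. The separable case is also listed as open in [HT].

I recall, but cannot confirm, a 2026 announcement of a counterexample to Problem 2 given by an $\ell_2$-sum of finite-dimensional spaces. If that is right, priority for the bare negative answers for bases and lattices may belong there. Such a sum has an unconditional finite-dimensional decomposition (UFDD), so it does not give the following theorem.

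### New results

**Theorem 1.** Let $1<p<\infty$. There are a reflexive Orlicz sequence space $X$, real or complex, with both indices equal to $p$, and Banach spaces $X_d$, $d\in\mathbb Z$, such that:

1. $X_0=X$, and $X_d\oplus X_{d'}\cong X_{d+d'}$ for all $d,d'$;
2. if $d\ne0$, then $X_d$ has no UFDD, even as a real space.

**Corollary 2.**

(a) $X$ has a symmetric basis and is not primary. In particular, the uniform primary factorisation property of [AK] does not imply primariness.

(b) A complemented subspace of a reflexive Orlicz sequence space need not have an unconditional basis, or even a UFDD.

(c) The spaces $X_d$ are pairwise non-isomorphic, and each is isomorphic to a complemented subspace of every other.

(d) If $p\ne2$ and $d\neq0$, then $X_d$ is not isomorphic to any Banach lattice.

Failures of the Schroeder–Bernstein property were first found by Gowers [G] and Gowers–Maurey [GM]. Part (c) shows that an Orlicz sequence space can fail it.

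### Method and credits

The starting point is an idea of de Rancourt and Kurka [RK, Section 4]. They combine finitely many dilates of an Orlicz function to obtain an equivalent function whose oscillation on a chosen range of scales has been removed. We do this with order statistics in place of their weighted sums. Besides removing an oscillation, order statistics recover its shape, and in that shape we encode a point of the sphere $S^3$.

Every operator then almost commutes with a nonlinear map that multiplies each coordinate by the encoded quaternion. This map is of Kalton–Peck type [KP], and the estimate is in the spirit of Rochberg–Weiss [RW]. A vector bundle supplies a projection on whose range the map has nonzero Fredholm index, and this index rules out a UFDD.

The last step is a nonlinear version of the familiar fact that quasidiagonal Fredholm operators have index zero. Index obstructions to isomorphism appear in [GM], and the projection comes from the theory of Chern insulators [PLB].

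## 2. The Orlicz function

Fix $1<p<\infty$ and put $q=p+1$. Let $\mathcal O$ be the class of functions $H:[0,\infty)\to[0,\infty)$ that vanish exactly at $0$ and satisfy
$$\lambda^qH(t)\le H(\lambda t)\le\lambda H(t)\qquad(0<\lambda\le1).$$
This class is closed under dilations, positive multiples, and finite maxima and minima. Its members satisfy $H(s+t)\le2^q(H(s)+H(t))$.

For $H\in\mathcal O$, the function $\bar H(t)=q\int_0^tH(u)\,du/u$ is convex, lies in $\mathcal O$, and satisfies $H\le\bar H\le qH$. For a family $x=(x_i)$ of vectors in a Euclidean space, put $\rho_H(x)=\sum_iH(|x_i|)$. Let $\|x\|_H$ be the Luxemburg norm defined by $\bar H$, and let $\ell_H$ be the corresponding Orlicz space. Then
$$q^{-1}\min(\|x\|_H,\|x\|_H^q)\le\rho_H(x)\le\max(\|x\|_H,\|x\|_H^q).\tag{1}$$

### A periodic profile

Identify $\mathbb R^4$ with the quaternions $\mathbb H$, with unit sphere $S^3$. Let $g_1,\dots,g_8$ be the four coordinate functions on $S^3$ and their negatives, and let $g_0=0$. Put $a_i(\theta)=2i+g_i(\theta)$, so that
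$$0=a_0\le a_1\le\dots\le a_8\le17.$$

Define $h(\theta,\sigma)$ to be even and $34$-periodic in $\sigma\in\mathbb R$, equal to $a_i(\theta)$ on $[2i,2i+1]$ for $0\le i\le8$, and affine on the intervals between these. Then $0\le h\le17$, and $h$ is $1$-Lipschitz in $\theta$ and $4$-Lipschitz in $\sigma$. Its key property is that, for every $\sigma$,
$$\text{the }(4i+1)\text{-st smallest of }h(\theta,\sigma+j),\ 0\le j\le33,\text{ equals }a_i(\theta).\tag{2}$$
Indeed, let $\beta$ be the fractional part of $\sigma$. The distances of the numbers $\sigma+j$ from $34\mathbb Z$ are $k+\beta$ and $k+1-\beta$, for $0\le k\le16$. The $(4i+1)$-st smallest lies in $[2i,2i+1]$, and $h(\theta,\cdot)$ is nondecreasing on $[0,17]$.

### Definition of the space

Choose an integer $A_1$ with $10/A_1\le\frac12\min(1,p-1)$, and put $A_{n+1}=2^{A_n^2}$. Fix a $1$-Lipschitz curve $\gamma:[0,\infty)\to S^3$ all of whose tails are dense. With $s_+=\max(s,0)$, define
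$$\theta_n(s)=\gamma\big(\log(A_{n+1}+s_+)\big),\qquad f_n(s)=A_n\,h\big(\theta_n(s),s_+/A_n^2\big),$$
$$f=\sum_{n\ge1}f_n,\qquad M(t)=t^pe^{-f(\log(1/t))},\qquad M(0)=0.$$
We have $f_n(0)=0$ and
$$0\le f_n\le17A_n,\qquad \operatorname{Lip}\theta_n\le1/A_{n+1},\qquad\operatorname{Lip}f_n\le5/A_n.\tag{3}$$
Hence $\operatorname{Lip}f\le10/A_1$, $M\in\mathcal O$ and $M(1)=1$. Our space is $X=\ell_M$.

For all $n$ and $u\ge0$, (3) gives
$$|f(s+u)-f(s)|\le17\sum_{k\le n}A_k+10u/A_{n+1}.$$
So both indices of $M$ equal $p$. By [LT1, Theorem 4.a.9], $X$ contains neither $c_0$ nor any $\ell_r$ with $r\ne p$. By James's theorem on unconditional bases, $X$ is reflexive.

## 3. A map that almost commutes with all operators

Let $I$ be a countably infinite set and $V$ a finite-dimensional Euclidean space. Put
$$W=\ell_M(I;V),\qquad \mathbf W=W\otimes_{\mathbb R}\mathbb H=\ell_M(I;V\otimes_{\mathbb R}\mathbb H).$$
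Boldface will always denote tensoring with $\mathbb H$. Quaternions act on $\mathbf W$ by left multiplication. A real-linear operator on $W$ extends to an operator on $\mathbf W$ that commutes with this action, and we denote the extension by the same letter.

A *null sequence* is a bounded sequence that tends to zero coordinatewise. By reflexivity, this is the same as a weakly null sequence. Null sequences are therefore preserved both by bounded operators and by coordinatewise domination.

Call $H\in\mathcal O$ *$K$-admissible* if
$$\limsup_k\rho_H(Tx_k)\le K\limsup_k\rho_H(x_k)$$
for every real-linear $T$ on $\mathbf W$ with $\|T\|_M\le1$ and every null sequence with $\|x_k\|_M\le1$. All coordinates of $x_k$ and $Tx_k$ have modulus at most $1$, so only the values of $H$ on $[0,1]$ matter.

**Lemma 3.** For $c>0$ and $0<\lambda\le1$, the function $cM(\lambda\,\cdot)$ is $2q$-admissible. If $H$ and $H'$ are $K$-admissible, then $\max(H,H')$ and $\min(H,H')$ are $2^{q+1}K$-admissible.

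*Proof.* Write $\rho=\rho_{\bar M}$. This modular is additive on disjoint vectors and uniformly continuous on bounded sets. Hence $\rho(x+x_k)-\rho(x_k)\to\rho(x)$ for every $x$ and every null sequence $(x_k)$.

Take $T$ and $(x_k)$ as in the definition, and consider a subsequence along which $\rho(x_k)\to a\le1$ and $\rho(Tx_k)\to b$. Let $m\in\mathbb N$ satisfy $ma\le1$. A sum of $m$ sufficiently separated terms has modular $ma+o(1)$, and its image has modular $mb+o(1)$. Since $T$ is a contraction, $mb\le1$. Taking $m=\lfloor1/a\rfloor$, or $m\to\infty$ if $a=0$, gives $b\le2a$. So $M$ is $2q$-admissible. Applying this to $(\lambda x_k)$ proves the first assertion.

For the maximum, use $\rho_{\max(H,H')}\le\rho_H+\rho_{H'}$. For the minimum, split $x_k=x_k'+x_k''$, where $x_k'$ consists of the coordinates at whose moduli $H\le H'$. Both parts are null sequences, and
$$\rho_{\min(H,H')}(Tx_k)\le2^q\big(\rho_H(Tx_k')+\rho_{H'}(Tx_k'')\big).$$
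Each of $\rho_H(x_k')$ and $\rho_{H'}(x_k'')$ is at most $\rho_{\min(H,H')}(x_k)$. ∎

For $n\ge2$ we use the following notation, suppressing $n$:
$$A=A_n,\qquad\delta=2^{-A^2},\qquad\omega(t)=\theta_n(\log(1/t)),$$
$$N(t)=M(t)e^{f_n(\log(1/t))},\qquad\|\cdot\|=\|\cdot\|_N.$$
By (3), the functions $N_i(t)=N(t)e^{-Ag_i(\omega(t))}$, $0\le i\le8$, lie in $\mathcal O$. Note that $N_0=N$. Also
$$\|x\|_M\le\|x\|\le e^{17A}\|x\|_M,\qquad|\omega(t)-\omega(t')|\le\delta\,|\log(t/t')|.\tag{4}$$

**Lemma 4.** Each $N_i$ is $(K_n/q)$-admissible, where $K_n=C_pe^{70A_{n-1}}$ and $C_p\ge1$ depends only on $p$.

*Proof.* Let $t=e^{-s}\le1$. Consider the dilates
$$M^{(j)}(t)=e^{pjA^2}M(e^{-jA^2}t)=t^pe^{-f(s+jA^2)},\qquad0\le j\le33.$$
By (3), the number $f(s+jA^2)$ differs from
$$f(s)-f_n(s)+A\,h\big(\theta_n(s),s/A^2+j\big)$$
by at most
$$17\sum_{k<n}A_k+\frac{33A^3}{A_{n+1}}+\frac{330A^2}{A_{n+1}}\le35A_{n-1}.$$
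The three terms come from the $f_k$ with $k<n$, $k=n$ and $k>n$ respectively.

By (2), the $(4i+1)$-st largest of the numbers $M^{(j)}(t)$ is therefore within a factor $e^{35A_{n-1}}$ of $e^{-2iA}N_i(t)$. An order statistic of $34$ functions is a maximum of minima with a bounded number of terms. Lemma 3 completes the proof. ∎

Since $A=2^{A_{n-1}^2}$, we have $K_n=A^{o(1)}$ as $n\to\infty$.

Define maps on $\mathbf W$ by
$$(\Gamma x)_i=\omega(|x_i|)\,x_i,\qquad\Omega x=\|x\|\,\Gamma(x/\|x\|),$$
with zero sent to zero. The map $\Omega$ is real-homogeneous and preserves the modulus of every coordinate. It is bijective, and $\Omega^{-1}$ is given by the same formula with the conjugate $\bar\omega$. Everything proved about $\Omega$ in this section therefore holds for $\Omega^{-1}$ too.

By (4), $a\,|\omega(a)-\omega(b)|\le\delta a\log(b/a)\le\delta b/e$ for $0<a\le b$. Taking $b=\sum_j|y_i^j|$ in each coordinate gives
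$$\Big\|\Gamma\sum_{j=1}^Jy^j-\sum_{j=1}^J\Gamma y^j\Big\|\le J\delta\sum_{j=1}^J\|y^j\|.\tag{5}$$
The bound $a\log(b/a)\le b-a$ shows that $\Gamma$ is $(1+\delta)$-Lipschitz. Moreover, for $\mu>0$,
$$\|\Omega x-\mu\Gamma(x/\mu)\|\le\delta\|x\|\,\big|\log(\mu/\|x\|)\big|.\tag{6}$$
Using (6) first with $\mu=\|x\|+\|y\|$ and then with $\mu=\max(\|x\|,\|y\|)$, we obtain
$$\|\Omega(x+y)-\Omega x-\Omega y\|\le4\delta(\|x\|+\|y\|),\qquad\|\Omega x-\Omega y\|\le2\|x-y\|.\tag{7}$$

**Proposition 5.** There are numbers $\varepsilon_n$ with $K_n\varepsilon_n\to0$ such that the following holds for all large $n$. If $T$ is an operator on $\mathbf W$ commuting with $\mathbb H$, and $(x_k)$ is a null sequence, then
$$\limsup_k\|Tx_k\|\le K_n\|T\|_M\limsup_k\|x_k\|,\tag{8}$$
$$\limsup_k\|T\Omega^{\pm1}x_k-\Omega^{\pm1}Tx_k\|\le\varepsilon_n\|T\|_M\limsup_k\|x_k\|.\tag{9}$$

*Proof.* By homogeneity, assume $\|T\|_M\le1$ and $\|x_k\|\le1$. Write $K=K_n$. Below, $C$ depends only on $p$. Inequality (8) follows from (1) and Lemma 4 with $i=0$.

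For (9), let $g$ be one of the four real coordinates of $\omega$, and put $(\Gamma_gx)_i=g(|x_i|)x_i$. Estimate (5) holds for $\Gamma_g$ with the same proof.

Put $\eta=A^{-1/2}$. Partition $[-1,1]$ into $J\le3/\eta$ intervals of length at most $\eta$, and choose $c_j$ in the $j$-th interval. Split $x_k=\sum_jx_k^j$ into disjoint vectors, according to the interval containing the value of $g$ at the modulus of each coordinate. Put $y_k^j=Tx_k^j$.

It suffices to work along subsequences on which all the norms $\|x_k^j\|$ converge. By (1), $\sum_j\|x_k^j\|^q\le q$. Hölder's inequality and (8) then give
$$\limsup_k\sum_j\|y_k^j\|\le CK\eta^{1/q-1}.$$

By Lemma 4, both functions $Ne^{\pm A(g-c_j)}$ are $(K/q)$-admissible. Their modulars at $x_k^j$ are at most $e^{A\eta}=e^{\sqrt A}$. Let $b_k^j$ be the part of $y_k^j$ on the coordinates at whose moduli $|g-c_j|>2\eta$. At each such coordinate, one of the two weights $e^{\pm A(g-c_j)}$ exceeds $e^{2\sqrt A}$. Hence
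$$\limsup_k q\rho_N(b_k^j)\le2Ke^{-\sqrt A}.$$
For large $n$ the right side is less than $1$, so (1) gives $\limsup_k\|b_k^j\|\le(2Ke^{-\sqrt A})^{1/q}$.

We now have three estimates:
$$\limsup_k\Big\|T\Gamma_gx_k-\sum_jc_jy_k^j\Big\|\le K\eta,$$
$$\|c_jy_k^j-\Gamma_gy_k^j\|\le2\eta\|y_k^j\|+2\|b_k^j\|,$$
$$\Big\|\sum_j\Gamma_gy_k^j-\Gamma_gTx_k\Big\|\le J\delta\sum_j\|y_k^j\|.$$
The first is (8) applied to the null sequence $\Gamma_gx_k-\sum_jc_jx_k^j$, whose terms have norm at most $\eta$. The second follows from the definition of $b_k^j$. The third is (5).

Together they bound $T\Gamma_gx_k-\Gamma_gTx_k$. Since $T$ commutes with $\mathbb H$, we can sum over the four coordinates of $\omega$ to bound $T\Gamma x_k-\Gamma Tx_k$. By (6) with $\mu=1$ and by (8), replacing $\Gamma$ with $\Omega$ costs at most $2K^2\delta$. Thus (9) holds with
$$\varepsilon_n=C\Big(KA^{-1/(2q)}+A^{1/2}\big(Ke^{-\sqrt A}\big)^{1/q}+K^2A\delta\Big).$$
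Finally, $K\varepsilon_n\to0$ because $K=A^{o(1)}$. ∎

## 4. A projection with nonzero index

### Blocks indexed by $\mathbb Z^4$

For $\theta\in S^3$ and $u\ge0$, put $\phi_\theta(u)=\sum_nA_nh(\theta,u/A_n^2)$. The terms with $A_n^2\ge u$ vanish, so
$$|\phi_\theta(u)-\phi_{\theta'}(u)|\le|\theta-\theta'|\sum_{A_n^2<u}A_n\le|\theta-\theta'|\,u.\tag{10}$$

Given $\theta$, there is a sequence $s\to\infty$ along which $\gamma(\log s)\to\theta$ and which is eventually divisible by each $34A_n^2$. This follows by a diagonal argument, since the tails of $\gamma$ are dense and a bounded change in $s$ changes $\gamma(\log s)$ by $O(1/s)$. Along this sequence,
$$f(s+u)-f(s)\to\phi_\theta(u)$$
uniformly for bounded $u\ge0$. Indeed, each summand converges uniformly, and the $n$-th is bounded by $5u/A_n$.

For $z\in\mathbb Z^4$, write $\langle z\rangle=2+|z|$ and $\hat z=z/|z|\in S^3$, with $\hat0=1$. By the preceding paragraph we can choose $s_z\ge\langle z\rangle$ such that
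$$|\gamma(\log s_z)-\hat z|\le\langle z\rangle^{-1},\qquad|f(s_z+u)-f(s_z)-\phi_{\hat z}(u)|\le1\quad(0\le u\le5\log\langle z\rangle).\tag{11}$$
Put $t_z=e^{-s_z}$. From now on, take $V=\mathbb C^r$ and
$$I=I_*\sqcup\bigsqcup_{z\in\mathbb Z^4}I_z,\qquad I_*\text{ infinite},\qquad|I_z|=\lceil1/M(t_z)\rceil.$$

Let $W_*=\ell_M(I_*;V)$. Let $U\subset W$ consist of the vectors that vanish on $I_*$ and are constant on each $I_z$. Averaging over the blocks is a contractive projection onto $U$.

Write the value on $I_z$ as $t_z\xi_z$, and regard $U$ as a space of sequences $(\xi_z)$. Its modular is
$$\sum_zM_z(|\xi_z|),\qquad M_z(t)=|I_z|\,M(t_zt).$$
Here $M_z\in\mathcal O$ and $1\le M_z(1)\le2$. So $\ell_1\subset U\subset c_0$ continuously, and $\sup_z|\xi_z|\le\|\xi\|_M$.

**Lemma 6.** The shifts $(\Sigma_v\xi)_z=\xi_{z-v}$ on $U$ satisfy $\|\Sigma_v\|_M\le C\langle v\rangle^8$.

*Proof.* There are $O(\langle v\rangle^8)$ sites with $|z|\le4\langle v\rangle^2$, and the triangle inequality handles these.

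For any other site, put $z'=z+v$. Then $\langle z'\rangle$ is comparable to $\langle z\rangle$, and $|\hat z'-\hat z|\le|z|^{-1/2}$. If $\max(\langle z\rangle^{-5},\langle z'\rangle^{-5})\le t\le1$, then (10) and (11) give
$$M_{z'}(t)\le C\exp\big(5|z|^{-1/2}\log\langle z\rangle\big)M_z(t)\le C'M_z(t).$$
For smaller $t$ we have $M_{z'}(t)\le2t\le C\langle z\rangle^{-5}$. Since $\sum_z\langle z\rangle^{-5}<\infty$, the lemma follows from (1). ∎

Define an isometry $F$ of $\mathbf U$ by $(F\xi)_z=\hat z\,\xi_z$.

**Lemma 7.** For each fixed $n$ and each null sequence $(\xi_k)$ in $\mathbf U$, we have $\|\Omega^{\pm1}\xi_k-F^{\pm1}\xi_k\|\to0$.

*Proof.* By homogeneity it suffices to treat normalized sequences. If $\|\xi\|=1$, then $|\xi_z|\le1$ and
$$(\Omega\xi)_z=\theta_n\big(s_z+\log(1/|\xi_z|)\big)\xi_z.$$
When $|\xi_z|\ge\langle z\rangle^{-5}$, (11) shows that this multiplier differs from $\hat z$ by at most
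$$d_z=\big(1+A_{n+1}+5\log\langle z\rangle\big)/\langle z\rangle.$$
Therefore
$$|(\Omega\xi-F\xi)_z|\le d_z|\xi_z|+2\min(|\xi_z|,\langle z\rangle^{-5}).$$
Along a null sequence, the first term tends to zero in norm because $d_z\to0$. The second tends to zero in $\ell_1$ by dominated convergence. The same bounds hold for the inverses. ∎

### The projection

Let $\Pi:\mathbb T^4\to M_r(\mathbb C)$ be a smooth function whose values are orthogonal projections. Let $c(\Pi)=\int_{\mathbb T^4}\mathrm{ch}_2(\operatorname{ran}\Pi)$ be the Chern character number of its range bundle.

The Fourier coefficients $\Pi_v$ of $\Pi$ decrease rapidly. By Lemma 6, the series
$$P=\sum_{v\in\mathbb Z^4}\Pi_v\Sigma_v$$
converges in operator norm on $U$. It defines a complex-linear projection, because $\Pi^2=\Pi$. Put $Y_\Pi=PU$.

We use the following known result. It is the Atiyah–Singer theorem [AS] for the twisted Dirac operator on the flat torus, written in Fourier coordinates. See [PLB] for the lattice formulation.

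**Index theorem.** On $\ell_2(\mathbb Z^4;\mathbb C^r\otimes\mathbb C^2)$, let $P$ be convolution by $(\Pi_v)$, and let $F$ be multiplication by $\hat z\in S^3=SU(2)$ acting on $\mathbb C^2$. Then $PFP+1-P$ is Fredholm with complex index $\pm c(\Pi)$, the sign depending only on orientation conventions.

**Lemma 8.** The commutator $[P,F]$ is compact on $\mathbf U$. If $c(\Pi)\ne0$, then the restrictions of $PF$ and $PF^{-1}$ to $\mathbf Y_\Pi$ are Fredholm, with opposite nonzero indices.

*Proof.* Each $[\Sigma_v,F]$ is a shift composed with a diagonal operator whose entries tend to zero. So it is compact, and hence so is $[P,F]$. It follows that
$$L=PFP+1-P\qquad\text{and}\qquad L'=PF^{-1}P+1-P$$
are inverse to each other modulo compact operators. It remains to show that $L$ has nonzero index on $\mathbf U$.

We have $L'L-1=PF^{-1}[P,F]P$. For every $m$, the $(z,z')$ entry of $[P,F]$ is $O(\langle z\rangle^{-1}\langle z-z'\rangle^{-m})$. So for each $a\ge0$, the operator $L'L-1$ maps sequences that are $O(\langle z\rangle^{-a})$ to sequences that are $O(\langle z\rangle^{-a-1})$. By iteration, every bounded solution of $L\xi=0$ decreases rapidly. The same holds for $L'$, whose matrix is the real transpose of that of $L$.

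The spaces $\mathbf U$, $\mathbf U^*$ and $\ell_2$ all lie between $\ell_1$ and $\ell_\infty$. Thus the kernels of $L$ and of its adjoint are the same for $\mathbf U$ as for $\ell_2$, and so is the index.

Finally, $\mathbb C^r\otimes_{\mathbb R}\mathbb H\cong\mathbb C^r\otimes_{\mathbb C}M_2(\mathbb C)$ is the sum of two copies of $\mathbb C^r\otimes\mathbb C^2$ as a left $\mathbb H$-module. By the index theorem, the real index of $L$ is $\pm4c(\Pi)$. ∎

## 5. The index rules out unconditional decompositions

**Proposition 9.** If $c(\Pi)\ne0$, then the real Banach space $Z=W_*\oplus Y_\Pi$ has no UFDD.

*Proof.* Write $Y=Y_\Pi$, and let $Q$ be a bounded projection of $W$ onto $Z$. Replacing $(F,\Omega)$ by $(F^{-1},\Omega^{-1})$ if necessary, we may assume that $PF|_{\mathbf Y}$ has negative index. It then has a finite-rank perturbation $S:\mathbf Y\to\mathbf Y$ that is an isomorphism onto a proper closed subspace.

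Suppose that $Z$ has a UFDD. Tensoring with $\mathbb H$ gives a UFDD of $\mathbf Z$ whose projections $\pi_B$, $B\subset\mathbb N$, commute with $\mathbb H$. Put
$$C_0=\sup_B\|\pi_BQ\|_M<\infty,\qquad\pi_m=\pi_{\{1,\dots,m\}},\qquad\tau_m=1-\pi_m.$$
By reflexivity the decomposition is shrinking. Neither $S$ nor $C_0$ depends on $n$.

Fix a large $n$, and use the norm $\|\cdot\|$ and the map $\Omega$ of Section 3. Define $G:\mathbf Z\to\mathbf Z$ by
$$G(x+\xi)=\Omega x+S\xi\qquad(x\in\mathbf W_*,\ \xi\in\mathbf Y).$$
This map is continuous, real-homogeneous and preserves null sequences. Its range lies in the proper closed subspace $\mathbf W_*\oplus S\mathbf Y$. By (7),
$$\|G(u+v)-Gu-Gv\|\le4\delta(\|u\|+\|v\|).\tag{12}$$
By (4), there is a constant $C_1\ge1$, independent of $n$, such that $D=\lceil C_1e^{17A}\rceil$ satisfies
$$\|\pi_BQ\|\le D,\qquad D^{-1}\|u\|\le\|Gu\|\le D\|u\|.\tag{13}$$

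If $(\xi_k)$ is a null sequence in $\mathbf Y$, then $S\xi_k-F\xi_k\to0$ because $[P,F]$ is compact. Lemma 7 and (7) therefore give, for every null sequence $(u_k)$ in $\mathbf Z$,
$$\limsup_k\|Gu_k-\Omega u_k\|\le8\delta\limsup_k\|u_k\|.\tag{14}$$

**Step 1: an approximate right inverse on the tails.** Put $R_m=\tau_mQ\Omega^{-1}$, so that $\|R_my\|\le D\|y\|$. We claim that if $n$ is large enough, then for all sufficiently large $m$,
$$\|\tau_mGR_my-y\|\le\tfrac12\|y\|\qquad(y\in\tau_m\mathbf Z).\tag{15}$$

Suppose instead that there are $m_k\to\infty$ and unit vectors $y_k\in\tau_{m_k}\mathbf Z$ violating (15). Put
$$v_k=Q\Omega^{-1}y_k,\qquad u_k=\tau_{m_k}v_k,\qquad w_k=Gu_k-y_k.$$
Since the decomposition is shrinking, all four sequences are null. Our assumption says that $\|\tau_{m_k}w_k\|>\frac12$.

After passing to a subsequence, choose integers $b_{k-1}<m_k<b_k$ such that $y_k$, $v_k$ and $w_k$ lie within $o(1)$ of the range of $\pi_{(b_{k-1},b_k]}$. Put
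$$B=\bigcup_k(m_k,b_k],\qquad T=\pi_BQ.$$
The single operator $T$ agrees with $\tau_{m_k}$ on these three vectors up to $o(1)$. Hence
$$Ty_k=y_k+o(1),\qquad T\Omega^{-1}y_k=u_k+o(1),\qquad Tw_k=\tau_{m_k}w_k+o(1).$$
By (9) and the Lipschitz bound in (7), $\limsup_k\|u_k-\Omega^{-1}y_k\|\le C_0\varepsilon_n$. By (7) and (14), it follows that
$$\limsup_k\|w_k\|\le2C_0\varepsilon_n+8\delta(1+C_0\varepsilon_n).$$
Applying (8) to $T$ and $(w_k)$ gives
$$\tfrac12\le C_0K_n\big(2C_0\varepsilon_n+8\delta(1+C_0\varepsilon_n)\big).$$
The right side tends to $0$ as $n\to\infty$. This proves the claim.

**Step 2: reduction to finite dimensions.** Choose $\psi\in\mathbf Z^*$ of norm one that vanishes on the range of $G$. Fix $m$ so large that (15) holds and $\|\psi\circ\tau_m\|<\frac12$. Drop the subscript $m$, and put $E=\pi\mathbf Z$. Since $\|\psi\circ\pi\|>\frac12$, there is $v\in E$ with $\psi(v)=1$ and $\|v\|\le2D$.

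For $x$ in the unit sphere of $E$, define recursively
$$u_0=x,\qquad y_j=\tau Gu_j,\qquad u_{j+1}=u_j-Ry_j.$$
Each $u_j$ is an odd continuous function of $x$, and $\pi u_j=x$.

We show by induction that $\|y_j\|\le D^2$ and $\|u_j\|\le1+jD^3$ for $0\le j\le D$. The case $j=0$ follows from (13). Suppose the bounds hold for some $j<D$. Then $\|Ry_j\|\le D^3$, which gives the bound on $u_{j+1}$. By (12) and (15),
$$\|y_{j+1}\|\le\|y_j-\tau GRy_j\|+4D\delta\big(\|u_j\|+\|Ry_j\|\big)\le\tfrac12\|y_j\|+8D^5\delta.$$
Since $\delta=2^{-A^2}$ and $D=\lceil C_1e^{17A}\rceil$, we have $D^a\delta\to0$ as $n\to\infty$ for every fixed $a$. So the induction closes when $n$ is large. The same recurrence gives
$$\|y_D\|\le\kappa:=2^{-D}D^2+16D^5\delta.$$
We may assume that $n$ was chosen so large that $3D^3\kappa<1$.

**Step 3: the Borsuk–Ulam theorem.** The map
$$x\longmapsto\pi Gu_D-\psi(\pi Gu_D)\,v$$
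is odd and continuous. It sends the unit sphere of the finite-dimensional space $E$ into the hyperplane $E\cap\ker\psi$. By the Borsuk–Ulam theorem it has a zero.

At this zero, the identity $\psi(Gu_D)=0$ gives $\pi Gu_D=-\psi(y_D)v$. Hence $\|Gu_D\|\le(2D+1)\kappa$. By (13),
$$1=\|\pi u_D\|\le D\|u_D\|\le D^2\|Gu_D\|\le3D^3\kappa<1,$$
a contradiction. ∎

## 6. Proofs of the main results

*Proof of Theorem 1.* It suffices to treat complex scalars, since the underlying real space of complex $\ell_M$ is isomorphic to real $\ell_M$.

Regard the tautological quaternionic line bundle over $\mathbb HP^1=S^4$ as a complex rank-two subbundle of the trivial bundle with fibre $\mathbb C^4$. It has $c_1=0$ and second Chern number $\pm1$. Pull it back by a smooth map $\mathbb T^4\to S^4$ of degree one, and let $\Pi$ be the orthogonal projection onto the resulting bundle. Then $c(\Pi)=\pm1$ and $c(1-\Pi)=-c(\Pi)$.

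Put $Y_+=Y_\Pi$ and $Y_-=Y_{1-\Pi}$, so that $Y_+\oplus Y_-=U$. For $d\ge1$, define
$$X_0=X,\qquad X_d=X\oplus Y_+^d,\qquad X_{-d}=X\oplus Y_-^d.$$

Symmetry of the basis gives $X\cong X\oplus X\cong W_*$. We also have $X\oplus U\cong X$, by the following standard argument. Let $U_\infty$ be defined like $U$, with every block $I_z$ repeated infinitely often. Averaging shows that $X\cong X'\oplus U_\infty$ for some $X'$. Relabelling the blocks shows that $U_\infty\oplus U\cong U_\infty$. Hence $X\oplus U\cong X$. These relations give assertion 1.

For assertion 2, apply Proposition 9 to the direct sum of $|d|$ copies of $\Pi$ if $d>0$, or of $1-\Pi$ if $d<0$. Its Chern character number is $\pm d\ne0$. ∎

*Proof of Corollary 2.* We have $X\cong X_1\oplus X_{-1}$, and neither summand has a UFDD. Since $X$ has a symmetric basis, this proves (a) and (b).

For (c), the relation $X_d\oplus X_{d'-d}\cong X_{d'}$ gives the complemented embeddings. If $X_d\cong X_{d'}$, then adding $X_{-d'}$ gives $X_{d-d'}\cong X$, so $d=d'$.

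For (d), it suffices to consider real scalars. Suppose a Banach lattice $E$ is isomorphic to $X_d$. Then $E$ is separable and reflexive, hence order continuous. It is not purely atomic, since its atoms would then give an unconditional basis. By [LT2, Theorem 1.b.14], $E$ has a band $E_0$ with $L_\infty(\mu)\subset E_0\subset L_1(\mu)$ continuously, for some atomless probability measure $\mu$.

By (1), $X$ satisfies a lower $q$-estimate. So $X$, and hence $E_0$, has finite cotype, and $E_0$ is $s$-concave for some $s<\infty$ [LT2, Section 1.f]. The inclusion $L_\infty(\mu)\to E_0$ is therefore $s$-summing [LT2, Theorem 1.d.10]. Pietsch's theorem gives a positive $\nu\in L_\infty(\mu)^*$ with
$$\|g\|_E^s\le\nu(|g|^s)\qquad(g\in L_\infty(\mu)).$$
The singular part of $\nu$ vanishes on each member of an increasing sequence of sets whose union has full measure. By order continuity it can be discarded, so we may assume that $\nu$ is a measure absolutely continuous with respect to $\mu$.

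Take a Rademacher sequence for the normalization of $\mu+\nu$. In $E$ it satisfies an upper $\ell_2$-estimate by Khintchine's inequality. It satisfies a lower $\ell_2$-estimate by the Paley–Zygmund inequality, the equivalence of $\mu+\nu$ and $\mu$, and the inclusion $E_0\subset L_1(\mu)$. Thus $\ell_2$ embeds in $X$, which is impossible when $p\ne2$ by Section 2. ∎
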